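\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\spr}[2]{\langle #1 , #2 \rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\begin{document}

\title[H\"older limit-periodic Schr\"odinger operators]{Absolutely continuous spectrum for H\"older continuous limit-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
 We consider Schr\"odinger operators on $\Z^d$, in any dimension, whose potential is approximated by periodic ones at a sufficiently fast polynomial rate. At every coupling, the absolutely continuous spectrum fills the spectrum up to a Lebesgue null set, and the singular states are exactly those with zero asymptotic velocity. Purely absolutely continuous spectrum is generic in the closure of the periodic potentials, while an open set of potentials undergoes a metal--insulator transition. Earlier results on absolutely continuous spectrum for $d\geq 2$ need super-exponential rates.

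 The main step is a sum rule. It bounds the time a periodic operator takes to reach its asymptotic velocity by a power of the period, uniformly in the potential.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the operators $H=H^V=\Delta+V$ on $\ell^2(\Z^d)$, $d\geq 1$, where $V:\Z^d\to\R$ is bounded and
\be
 \Delta=\sum_{i=1}^d (S_i+S_i^*),\qquad S_i\psi(n)=\psi(n+e_i).
\ee
We call $V$ $p$-periodic if $V(n+p_ie_i)=V(n)$ for all $n$ and $i$. Fix periods $p^0=(1,\dots,1),p^1,p^2,\dots$ such that $p^j_i$ divides $p^{j+1}_i$ and the volumes $P_j=p^j_1\cdots p^j_d$ increase strictly. Let $V_j$ be a $p^j$-periodic potential closest to $V$ in $\ell^\infty(\Z^d)$. For $\alpha>0$, let $\cL^\alpha$ be the Banach space of limit-periodic potentials with
\be
 \|V\|_\alpha=\|V\|_\infty+\sup_{j\geq 0}P_{j+1}^{\alpha}\|V-V_j\|_\infty<\infty .
\ee
It contains every sum $V^1+V^2+\dots$ of $p^j$-periodic potentials with $\|V^j\|_\infty\leq CP_j^{-\alpha}$. For $p^j=(2^j,\dots,2^j)$, it consists of the functions that are H\"older continuous of order $d\alpha$ in the $2$-adic metric. The triangle inequality gives $\|V_j\|_\alpha\leq 2\|V\|_\alpha$.

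Let $X_i$ be multiplication by $n_i$, and let $v_i=\I[H,X_i]=\I(S_i-S_i^*)$. The mean velocity up to time $T$ is
\be
 A_i(T)=\frac1T\int_0^T\E^{\I tH}v_i\E^{-\I tH}dt=\frac{\E^{\I TH}X_i\E^{-\I TH}-X_i}{T},
 \qquad \|A_i(T)\|\leq 2.
\ee
If the strong limits $Q_i=\lim_{|T|\to\infty}A_i(T)$ exist, we call $Q=(Q_1,\dots,Q_d)$ the \emph{asymptotic velocity} and write $\ker Q=\bigcap_i\ker Q_i$. The $Q_i$ are self-adjoint, and they commute with $H$ because $\|[H,A_i(T)]\|\leq 4/|T|$. For $\psi$ in the domain of $X_i$, we have $\|X_i\E^{-\I tH}\psi\|/t\to\|Q_i\psi\|$. So a state moves ballistically when it is not in $\ker Q$.

We write $\mathcal H_{\ac}$ for the absolutely continuous subspace. We write $\Sigma_{\ac}(H)$ for the essential support of the absolutely continuous spectrum, that is, the set of energies at which the spectral measure of some $\delta_n$ has positive density. Our main theorem needs no smallness assumption.

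\begin{theorem}\label{thm:main}
 Let $d\geq 1$, $\alpha\geq 10d+3$, and $V\in\cL^\alpha$.
 \begin{enumerate}
  \item The set $\sigma(H)\setminus\Sigma_{\ac}(H)$ has Lebesgue measure zero, and
   \be\label{eq:thouless}
    |\Sigma_{\ac}(H)|=\lim_{j\to\infty}|\sigma(\Delta+V_j)|.
   \ee
  \item The asymptotic velocity exists, and $\mathcal H_{\ac}=(\ker Q)^\perp$.
  \item The singular parts of all spectral measures are carried by a set of Hausdorff dimension at most $9d/(\alpha-2)$.
 \end{enumerate}
\end{theorem}

Thus $H$ has absolutely continuous spectrum if and only if its spectrum has positive measure, and if and only if some state moves ballistically. Formula \eqref{eq:thouless} is a rigorous form of the Thouless criterion \cite{et}: the total bandwidth of the periodic approximations decides whether the system is a metal.

In dimension one, absolutely continuous spectrum for very rapidly convergent potentials goes back to Avron and Simon \cite{as}; see \cite{eg,dg1} for $\ell^2(\Z)$. Fillman \cite{fi} proved ballistic transport under exponential rates, and Gomez Solis \cite{gs1,gs2} has recent refinements. For $d=1$, part (i) can be deduced from a theorem of Last \cite{la}. That theorem rests on Kotani theory, which is not available for $d\geq 2$.

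In higher dimensions, Karpeshina and Lee \cite{kl} found absolutely continuous spectrum at high energies on $L^2(\R^2)$, and ballistic lower bounds in that setting are in \cite{klss}. Kr\"uger \cite{kr} obtained purely absolutely continuous spectrum on $\Z^d$ for every $d$. These works require super-exponential rates. In \cite{kr}, the $j$th term of the potential must be smaller than $\exp(-P_j^2)$. On the other side, P\"oschel \cite{po} and Damanik and Gan \cite{dg2} constructed limit-periodic operators with pure point spectrum. One of P\"oschel's examples, modelled on $\alpha=1$, has an interval as its spectrum. So (i) fails without an assumption on the rate.

The ballistic part of the spectrum is already under control for $\alpha>2$. Define the measures
\be
 \nu_n(F)=\nu_n^V(F)=\sum_{i=1}^d\|\chi_F(H)Q_i\delta_n\|^2,\qquad F\subseteq\R .
\ee

\begin{theorem}\label{thm:ball}
 Let $\alpha>2$ and $\kappa=\frac{\alpha-2}{5\alpha+2}$. For $V\in\cL^\alpha$, the asymptotic velocity exists and $(\ker Q)^\perp\subseteq\mathcal H_{\ac}$. If $\|V\|_\alpha,\|W\|_\alpha\leq R$, then for all $i$ and $n$
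 \be\label{eq:cont}
  \|(Q_i^V-Q_i^W)\delta_n\|+\|\nu_n^V-\nu_n^W\|_{\mathrm{TV}}\leq C(d,\alpha,R)\,\|V-W\|_\infty^{\kappa}.
 \ee
\end{theorem}

The second norm in \eqref{eq:cont} is the total variation, so absolutely continuous spectrum is stable in $\cL^\alpha$. Let $\cL^\alpha_0$ be the closure in $\cL^\alpha$ of the $p^j$-periodic potentials, $j\geq0$. Let $\Pi^V$ be the projection onto $\ker Q^V$. By Theorem~\ref{thm:ball}, its range contains the singular subspace.

\begin{theorem}\label{thm:generic}
 Let $\alpha>2$.
 \begin{enumerate}
  \item Let $W$ be $p^j$-periodic for some $j$, and let $V\in\cL^\alpha$. As $\lambda\to0$,
   \[
    |\sigma(\Delta+W)\setminus\Sigma_{\ac}(\Delta+W+\lambda V)|=O(|\lambda|^{\frac{\kappa}{2d}}),\qquad
    \sup_n\|\Pi^{W+\lambda V}\delta_n\|\to0 .
   \]
  \item For $V$ in a dense $G_\delta$ subset of $\cL_0^\alpha$ and all $\lambda\in\R$, the operator $\Delta+\lambda V$ has purely absolutely continuous spectrum and $\ker Q=\{0\}$.
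 \end{enumerate}
\end{theorem}

Part (ii) is the opposite of what happens in the uniform topology. There, for $d=1$, the generic spectrum has measure zero \cite{av}.

Unlike the class treated in \cite{kr}, the space $\cL^\alpha$ contains insulators as well as metals. Take $p^j=(2^j,\dots,2^j)$ and put $\rho(n,m)=\inf\{P_j^{-\alpha}: n-m\in 2^j\Z^d\}$. Call $V\in\cL^\alpha$ \emph{separating} if $|V(n)-V(m)|\geq c\rho(n,m)$ for some $c>0$ and all $n,m$.

\begin{theorem}\label{thm:mit}
 Let $p^j=(2^j,\dots,2^j)$ and $\alpha>2$.
 \begin{enumerate}
  \item The separating potentials form a non-empty open subset of $\cL^\alpha$. For each of them, $\Delta+\lambda V$ has absolutely continuous spectrum and ballistic states if $|\lambda|$ is small. It has an orthonormal basis of exponentially decaying eigenfunctions if $|\lambda|$ is large.
  \item If $d\geq2$, there is $V\in\cL^\alpha$ such that $0$ is an eigenvalue of $\Delta+\lambda V$ for every $\lambda\neq0$.
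 \end{enumerate}
\end{theorem}

By \eqref{eq:cont}, the velocity goes to zero continuously at the transition in (i). Part (ii) shows that Theorem~\ref{thm:generic}~(i) cannot be improved to purely absolutely continuous spectrum. We do not claim that the exponents $2$ and $10d+3$ are optimal.

To explain the proofs, we recall Floquet theory. Let $W$ be $p$-periodic, $P=p_1\cdots p_d$, and $\Lambda=\Z^d/(p_1\Z\times\dots\times p_d\Z)$. Give $\T^d=(\R/2\pi\Z)^d$ its normalized measure. A bounded operator $B$ is $p$-periodic if it commutes with all $S_i^{p_i}$. It then has fibers $B(k)$ on $\ell^2(\Lambda)$, with $\|B(k)\|\leq\|B\|$ and
\be\label{eq:floq}
 \|B\delta_n\|^2=\int_{\T^d}\|B(k)\delta_n\|^2dk .
\ee
The fibers of $H^W$ are
\be
 H(k)=\sum_{i=1}^d(\E^{\I k_i}S_i+\E^{-\I k_i}S_i^*)+W,
\ee
and those of $v_i$ are $\partial_iH(k)$. Let $E_1(k)\leq\dots\leq E_P(k)$ be the eigenvalues of $H(k)$, and let $\psi_\ell(k)$ be orthonormal eigenvectors. The eigenvalues are simple for almost every $k$ (Lemma~\ref{lem:simple}). Define $Q_i^W$ by $Q_i^W(k)\psi_\ell=(\partial_iE_\ell)\psi_\ell$. It is known that this is the asymptotic velocity; see \cite{ak} for the continuum case. What we need is a rate.

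\begin{theorem}\label{thm:sum}
 For every $p$-periodic potential $W$ and every $i$,
 \be\label{eq:sum}
  \int_{\T^d}\sum_{\ell<m}\frac{|\spr{\psi_\ell}{\partial_iH\,\psi_m}|^2}{E_m-E_\ell}\,dk\leq\frac{P^2}{2}.
 \ee
 If $B$ is a $p$-periodic operator with $\|B\|\leq1$, then for all $n$ and $T\neq0$
 \be\label{eq:perrate}
  \|(A_i^W(T)-Q_i^W)B\delta_n\|\leq\sqrt2\,P\,|T|^{-1/2}.
 \ee
\end{theorem}

Kr\"uger bounds the gaps $E_{\ell+1}-E_\ell$ and the velocities $\partial_dE_\ell$ from below for most $k$. Such bounds are at best exponentially small, since bands can be exponentially thin. Theorem~\ref{thm:sum} avoids lower bounds altogether. It says that close eigenvalues are rarely coupled by the velocity. The inequality \eqref{eq:sum} is a version of the $f$-sum rule used by Kohn \cite{ko}.

We pass to the limit by comparing time evolutions, as in \cite{fi}. Set
\be
 \beta=\frac{\alpha-2}{2\alpha+2},\qquad T_j=P_j^{2(\alpha+1)/3}.
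\ee

\begin{proposition}\label{prop:rate}
 Let $\alpha>2$ and $\|V\|_\alpha\leq R$. Then $Q=Q^V$ exists. If $B$ is a $p^j$-periodic operator with $\|B\|\leq1$, then for all $i$ and $n$
 \begin{align}
  \|(A_i(T)-Q_i)B\delta_n\|&\leq C|T|^{-\beta}\qquad\text{for }|T|\geq T_j,\label{eq:rate}\\
  \|(Q_i-Q_i^{V_j})B\delta_n\|&\leq CP_j^{-(\alpha-2)/3}.\label{eq:QQ}
 \end{align}
 The constant $C$ depends only on $\alpha$ and $R$.
\end{proposition}

\begin{proof}
 Duhamel's formula gives
 \be\label{eq:duhamel}
  \|A_i^V(T)-A_i^W(T)\|\leq 2|T|\,\|V-W\|_\infty .
 \ee
 Given $|T|\geq T_j$, choose $l\geq j$ with $T_l\leq|T|<T_{l+1}$. Then $P_l|T|^{-1/2}\leq|T|^{-\beta}$ and $|T|P_{l+1}^{-\alpha}\leq|T|^{-\beta}$. The operator $B$ is also $p^l$-periodic. So \eqref{eq:perrate} and \eqref{eq:duhamel} yield
 \be\label{eq:dyadic}
  \|(A_i(T')-Q_i^{V_l})B\delta_n\|\leq C|T|^{-\beta}\qquad\text{for }|T|\leq|T'|\leq2|T|.
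 \ee
 In particular, $\|(A_i(T')-A_i(T))B\delta_n\|\leq C|T|^{-\beta}$ for these $T'$, of either sign. Summing over dyadic ranges, we see that $A_i(T)B\delta_n$ converges as $|T|\to\infty$, at the rate \eqref{eq:rate}. The case $j=0$, $B=1$ gives the strong limit. Finally, \eqref{eq:QQ} follows from \eqref{eq:rate} and \eqref{eq:dyadic} with $T=T'=T_j$.
\end{proof}

Sections~\ref{sec:sum} and~\ref{sec:waves} deal with a single periodic operator. Section~\ref{sec:ac} shows that the rate \eqref{eq:rate} forces absolute continuity on the range of $Q$, and Section~\ref{sec:sing} treats $\ker Q$. Theorem~\ref{thm:mit} is proved in the appendices.

\section{The sum rule}\label{sec:sum}

Here we prove Theorem~\ref{thm:sum}. Let $D(k,E)=\det(E-H(k))$, and let
\be
 f(k)=\prod_{\ell=1}^P\partial_ED(k,E_\ell(k))
\ee
be the resultant of $D$ and $\partial_ED$. It is a trigonometric polynomial in $k$, and it vanishes exactly where $H(k)$ has a multiple eigenvalue. The first assertion of the next lemma, and its proof, are due to Kr\"uger \cite{kr}.

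\begin{lemma}\label{lem:simple}
 The function $f$ does not vanish identically, and $\ker Q^W=\{0\}$.
\end{lemma}

\begin{proof}
 In the Fourier basis of $\ell^2(\Lambda)$, the matrix $H(k)-W$ is diagonal with entries $\sum_i2\cos(k_i+2\pi m_i/p_i)$, $m\in\Lambda$. Take $k_i=\I y_i$ with $1\ll y_1\ll\dots\ll y_d$. By looking at the last index at which two values of $m$ differ, we see that these entries are more than $2\|W\|_\infty$ apart. So $H(k)$ has $P$ distinct eigenvalues, and $f(k)\neq0$.

 Each $E_\ell$ is real analytic on the open set $\{f\neq0\}\subseteq\T^d$, which has full measure. If $\ker Q^W\neq\{0\}$, then some $\nabla E_\ell$ vanishes on a set of positive measure. So $E_\ell$ equals a constant $E$ on an open set, and $D(k,E)=0$ for all $k\in\C^d$. This is impossible, since for $k=(\I y,0,\dots,0)$ the matrix $H(k)-E=\E^yS_1^*+O(1)$ is invertible when $y$ is large.
\end{proof}

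\begin{proof}[Proof of Theorem~\ref{thm:sum}]
 Write $\theta=k_i$, let primes denote $\partial_\theta$, and put $v_{\ell m}=\spr{\psi_\ell}{H'\psi_m}$. For almost every choice of the other coordinates, $f$ has finitely many zeros in $\theta$. Fix such a choice. For $1\leq r<P$, consider
 \[
  s_r(\theta)=E_1(\theta)+\dots+E_r(\theta)=\min_{Y}\operatorname{tr}(YH(\theta)),
 \]
 where $Y$ runs through the orthogonal projections of rank $r$. Since $\|H''\|\leq2$, the function $s_r-r\theta^2$ is a minimum of concave functions, hence concave. By Rellich's theorem, $s_r$ is piecewise analytic. By concavity, $s_r'$ can only jump downwards. As $s_r'$ is periodic, the pointwise second derivative satisfies $\int s_r''\,d\theta\geq0$.

 Away from the zeros of $f$, second order perturbation theory gives
 \[
  E_\ell''=\spr{\psi_\ell}{H''\psi_\ell}+2\sum_{m\neq\ell}\frac{|v_{\ell m}|^2}{E_\ell-E_m}.
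 \]
 When we sum over $\ell\leq r$, the terms with $m\leq r$ cancel. Therefore
 \[
  s_r''\leq 2r-2\sum_{\ell\leq r<m}\frac{|v_{\ell m}|^2}{E_m-E_\ell},
  \qquad\text{and so}\qquad
  \int_{\T^d}\sum_{\ell\leq r<m}\frac{|v_{\ell m}|^2}{E_m-E_\ell}\,dk\leq r .
 \]
 Every pair $\ell<m$ occurs for at least one $r$. Summing over $r$ proves \eqref{eq:sum}.

 In the basis $\psi_\ell$, the fiber of $A_i^W(T)-Q_i^W$ has zero diagonal. Its other entries are $v_{\ell m}(\E^{\I T\omega}-1)/(\I T\omega)$ with $\omega=E_\ell-E_m$. Since $|\E^{\I x}-1|^2\leq2|x|$, the square of its Hilbert--Schmidt norm is at most $4/|T|$ times the integrand in \eqref{eq:sum}. Now \eqref{eq:perrate} follows from \eqref{eq:floq}.
\end{proof}

\section{Fast and slow Bloch waves of a periodic operator}\label{sec:waves}

We keep the $p$-periodic potential $W$ and prove two estimates that are polynomial in $P$ and independent of $W$. The first says that every large part of the spectrum carries fast Bloch waves.

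\begin{lemma}\label{lem:fast}
 Let $F$ be a Borel set of measure $b>0$ that lies within distance $b/(8P)$ of $\sigma(H^W)$. Then
 \be
  \sum_{n\in\Lambda}\nu_n^W(F)\geq c(d)\,b^{2d}P^{1-2d}.
 \ee
\end{lemma}

\begin{proof}
 Put $\eta=b/(8P)$. Remove from $F$ all points within distance $\eta$ of one of the $2P$ numbers $\min E_\ell$, $\max E_\ell$. What remains has measure at least $b/2$. It is a disjoint union of sets
 \[
  F_\ell\subseteq(\min E_\ell+\eta,\ \max E_\ell-\eta),\qquad 1\leq\ell\leq P.
 \]
 Suppose that $F_\ell\neq\emptyset$. Then $\eta\leq2d$, since a band has length at most $4d$. Let $k^-,k^+\in[0,2\pi]^d$ be a minimum point and a maximum point of $E_\ell$. Let $y\perp k^+-k^-$ with $|y|<\eta/(2\sqrt d)$. As $|\nabla E_\ell|\leq2\sqrt d$, the function $E_\ell$ takes every value in $F_\ell$ on the segment from $k^-+y$ to $k^++y$. So for almost every $y$, the integral of $|\nabla E_\ell|\chi_{F_\ell}(E_\ell)$ over this segment is at least $|F_\ell|$. The segments form a cylinder that covers $\T^d$ a bounded number of times. Hence
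 \[
  \int_{\T^d}|\nabla E_\ell|\,\chi_{F_\ell}(E_\ell)\,dk\geq c\,\eta^{d-1}|F_\ell| .
 \]
 By \eqref{eq:floq} and two applications of the Cauchy--Schwarz inequality,
 \[
  \sum_{n\in\Lambda}\nu_n^W(F)=\sum_\ell\int_{\T^d}|\nabla E_\ell|^2\chi_F(E_\ell)\,dk
  \geq c^2\eta^{2d-2}\sum_\ell|F_\ell|^2\geq c^2\eta^{2d-2}\frac{b^2}{4P}.\qedhere
 \]
\end{proof}

The second estimate says that the slow Bloch waves occupy few energies. It is a quantitative Sard theorem in the spirit of Yomdin \cite{yo}. For $\gamma>0$, let $Z_\gamma$ be the $p$-periodic projection whose fiber projects onto the span of the $\psi_\ell(k)$ with $|\nabla E_\ell(k)|\leq\gamma$.

\begin{lemma}\label{lem:slow}
 Let $\gamma>0$ and $0<\eta<1$. There are at most $C(d,\eta)P^{3d}$ disjoint intervals of length $2\pi\gamma$ whose union $I$ satisfies
 \be
  \|\chi_{\R\setminus I}(H^W)Z_\gamma\delta_n\|\leq\eta\qquad\text{for all }n .
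 \ee
\end{lemma}

\begin{proof}
 Partition $\R$ into half-open intervals $J$ of length $2\pi\gamma$, and put
 \[
  G_{\ell,J}=\{k\in\T^d:\ f(k)\neq0,\ |\nabla E_\ell(k)|\leq\gamma,\ E_\ell(k)\in J\}.
 \]
 We claim that for fixed $\ell$, a circle parallel to a coordinate axis meets at most $36P^2$ of these sets.

 Let $\theta$ be the variable on the circle. We may assume that $f\not\equiv0$ there. As in \cite{kr}, we use a second kind of resultant,
 \[
  g_\pm(\theta)=\prod_{m=1}^P(\partial_\theta D\pm\gamma\,\partial_ED)(\theta,E_m)=f(\theta)\prod_{m=1}^P(\pm\gamma-E_m'(\theta)).
 \]
 The coefficients of $D$ have degree at most $P$ in $\theta$. So $f$ and $g_\pm$ are trigonometric polynomials of degree at most $2P^2$. If $g_\pm\equiv0$, then one of Rellich's analytic eigenvalue branches has derivative $\pm\gamma$ on all of $\R$. This is impossible because the branches are bounded. Thus $fg_+g_-$ has at most $12P^2$ zeros, which cut the circle into at most $12P^2$ arcs. On each arc, $|E_\ell'|-\gamma$ has constant sign. If an arc meets some $G_{\ell,J}$, then $|E_\ell'|<\gamma$ on it, so it meets at most two of these sets. Each zero lies in at most one of them. This proves the claim.

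 Let $\pi_i$ be the projection along the $i$th axis. The claim gives $\sum_J|\pi_iG_{\ell,J}|\leq36P^2$. The Loomis--Whitney inequality \cite{lw} states that $|G|^{d-1}\leq\prod_i|\pi_iG|$. Combining it with the inequality of arithmetic and geometric means, and summing over the non-empty sets, we get
 \[
  \sum_{\ell,J}|G_{\ell,J}|^{1-1/d}\leq N,\qquad N=36P^3.
 \]
 So the sets with $|G_{\ell,J}|\leq(\eta^2/N)^d$ have total measure at most $\eta^2$, and there are at most $N^d\eta^{2-2d}$ other sets. Let $I$ be the union of the intervals $J$ belonging to these other sets. The lemma follows from \eqref{eq:floq} and $|\psi_\ell(k;n)|\leq1$.
\end{proof}

\section{Proof of absolutely continuous spectrum}\label{sec:ac}

The next proposition does not use limit-periodicity. It is a commutator argument related to Mourre's method \cite{mo}, with a rate of convergence taking the place of positivity. Let $\Gamma_h$ be the centered Gaussian density of variance $h^2$.

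\begin{proposition}\label{prop:ac}
 Let $V$ be a bounded potential for which $Q_i$ exists. Suppose that for some $n$, some $K\geq 4$, and some $\beta\in(0,1)$,
 \be\label{eq:hyp}
  \|(A_i(T)-Q_i)\delta_n\|\leq K|T|^{-\beta}\qquad\text{for }|T|\geq1 .
 \ee
 Then the spectral measure $\nu$ of $Q_i\delta_n$ is absolutely continuous, and
 \be\label{eq:besov}
  \|\nu-\nu*\Gamma_h\|_{\mathrm{TV}}\leq C(K,\beta)\,h^{\beta/2}\qquad\text{for }0<h\leq1.
 \ee
\end{proposition}

\begin{proof}
 We drop the index $i$ and write $X=X_i-n_i$, so that $X\delta_n=0$. Since $K\geq4$, the bound \eqref{eq:hyp} holds for all $T\neq0$. Put
 \[
  \psi(s)=\E^{-\I sH}\delta_n,\qquad r(s)=s(A(s)-Q)\delta_n,\qquad \|r(s)\|\leq K|s|^{1-\beta}.
 \]
 From $\E^{\I sH}X\E^{-\I sH}=X+sA(s)$ and $[Q,H]=0$, we obtain
 \begin{align}
  X\psi(s)&=sQ\psi(s)+\E^{-\I sH}r(s),\label{eq:id1}\\
  (A(T)-Q)\psi(s)&=T^{-1}\E^{-\I sH}\big(r(s+T)-r(s)\big).\label{eq:id2}
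 \end{align}
 We also have $\|[\E^{\I sH}v\E^{-\I sH},X]\|=\|[v,X-sA(-s)]\|\leq2+8|s|$. Hence
 \be\label{eq:comm}
  \|[A(T),X]\|\leq10\,T\qquad\text{for }T\geq1.
 \ee

 Let $t=1/h\geq1$, and let $g(s)=c\,t^{-1/2}\E^{-s^2/t^2}$ with $\int g^2=1$. Define
 \be\label{eq:u}
  u(E)=\frac1{\sqrt{2\pi}}\int_\R\E^{\I sE}g(s)\psi(s)\,ds .
 \ee
 By the spectral theorem, $\|Qu(E)\|^2=(\nu*\Gamma_h)(E)$. Let $\|\cdot\|_2$ be the norm of $L^2(\R;\ell^2(\Z^d))$, and let $1\leq T\leq t$. Plancherel's theorem gives $\|u\|_2=1$. Together with \eqref{eq:id1} and \eqref{eq:id2}, it also gives
 \[
  \|Xu\|_2\leq Ct,\qquad \|Qu'-\I Xu\|_2\leq Ct^{1-\beta},\qquad\|(A(T)-Q)u\|_2\leq Ct^{1-\beta}/T .
 \]
 Now we write
 \begin{align*}
  (\nu*\Gamma_h)'&=2\operatorname{Re}\spr{Qu}{Qu'}\\
  &=2\operatorname{Re}\spr{Qu}{Qu'-\I Xu}+2\operatorname{Re}\spr{(Q-A(T))u}{\I Xu}+\spr{u}{\I[A(T),X]u}.
 \end{align*}
 By the Cauchy--Schwarz inequality and \eqref{eq:comm}, the $L^1$ norm of this function is at most $C(t^{1-\beta}+t^{2-\beta}/T+T)$. The choice $T=t^{1-\beta/2}$ yields
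 \[
  \|(\nu*\Gamma_h)'\|_{L^1}\leq Ch^{-1+\beta/2}.
 \]
 Since $\partial_h\Gamma_h=h\Gamma_h''=h\,\Gamma'_{h/\sqrt2}*\Gamma'_{h/\sqrt2}$ and $\|\Gamma_h'\|_{L^1}\leq1/h$, it follows that
 \[
  \|\partial_h(\nu*\Gamma_h)\|_{L^1}\leq Ch^{-1+\beta/2}.
 \]
 This is integrable at $h=0$. So $\nu*\Gamma_h$ converges in $L^1$ as $h\to0$, at the rate \eqref{eq:besov}. The limit is the density of $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
 By Proposition~\ref{prop:rate} with $j=0$ and $B=1$, the velocity exists and \eqref{eq:hyp} holds with $K=K(\alpha,R)$. So every $Q_i\delta_n$ lies in $\mathcal H_{\ac}$. These vectors span a dense subspace of $(\ker Q)^\perp$.

 For \eqref{eq:cont}, we may assume that $0<\eps=\|V-W\|_\infty\leq1$. Put $t=1/h=\eps^{-2/(2+\beta)}$, so that $t^{-\beta/2}=t\eps=\eps^\kappa$. By \eqref{eq:rate} and \eqref{eq:duhamel},
 \[
  \|(Q_i^V-Q_i^W)\delta_n\|\leq C(t^{-\beta}+t\eps)\leq C\eps^\kappa .
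 \]
 Define $u^V$ and $u^W$ by \eqref{eq:u}. The function $Q_i^Vu^V$ is the Fourier transform of $g(s)\E^{-\I sH^V}Q_i^V\delta_n$, and likewise for $W$. By Plancherel's theorem and Duhamel's formula,
 \[
  \|Q_i^Vu^V-Q_i^Wu^W\|_2\leq\|(Q_i^V-Q_i^W)\delta_n\|+Ct\eps\leq C\eps^\kappa .
 \]
 Hence $\|(\nu_n^V-\nu_n^W)*\Gamma_h\|_{L^1}\leq C\eps^\kappa$. By \eqref{eq:besov}, removing the convolution costs at most $Ch^{\beta/2}=C\eps^\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (i)]
 Let $F=\sigma(H)\setminus\Sigma_{\ac}(H)$, and suppose that $b=|F|>0$. The measures $\nu_n^V$ are absolutely continuous, so $\nu_n^V(F)=0$ for all $n$. The set $F$ lies within distance $\|V-V_j\|_\infty\leq CP_j^{-\alpha}$ of $\sigma(\Delta+V_j)$. So Lemma~\ref{lem:fast} applies to $W=V_j$ when $j$ is large. Combining it with \eqref{eq:cont}, we get
 \[
  c\,b^{2d}P_j^{1-2d}\leq\sum_{n\in\Lambda}\nu_n^{V_j}(F)\leq CP_j^{1-\alpha\kappa}.
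 \]
 Since $\alpha\kappa>(\alpha-3)/5\geq2d$, this fails for large $j$. Hence $|F|=0$.

 It remains to show that $|\sigma(\Delta+V_j)|\to|\sigma(H)|$. Each of these two spectra lies within distance $CP_j^{-\alpha}$ of the other. As $\sigma(H)$ is compact, we get $\limsup|\sigma(\Delta+V_j)|\leq|\sigma(H)|$. As $\sigma(\Delta+V_j)$ consists of at most $P_j$ intervals, we get $|\sigma(H)|\leq|\sigma(\Delta+V_j)|+CP_j^{1-\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
 Let $F=\sigma(\Delta+W)\setminus\Sigma_{\ac}(\Delta+W+\lambda V)$ with $|\lambda|\leq1$. Then $\nu_n^{W+\lambda V}(F)=0$ for all $n$. Lemma~\ref{lem:fast} and \eqref{eq:cont} give $|F|^{2d}\leq C|\lambda|^\kappa$, with $C$ independent of $\lambda$. This is the first claim of (i).

 Next, for any $U\in\cL^\alpha$,
 \be\label{eq:inf}
  \|\Pi^U\delta_n\|=\inf\Big\|\delta_n-\sum_{i=1}^dQ_i^U\varphi_i\Big\|,
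 \ee
 where the infimum is over finitely supported $\varphi_1,\dots,\varphi_d$. For $U=W$ it equals zero, by Lemma~\ref{lem:simple}. So given $\eta>0$, we can choose $\varphi_i$ for which the norm on the right is at most $\eta$. By the periodicity of $W$, their $\ell^1$ norms can be bounded independently of $n$. Then \eqref{eq:cont} gives $\sup_n\|\Pi^{W+\lambda V}\delta_n\|\leq\eta+C(\eta)|\lambda|^\kappa$, which finishes (i).

 By \eqref{eq:cont} and \eqref{eq:inf}, the function $U\mapsto\|\Pi^U\delta_n\|$ is an infimum of continuous functions on $\cL^\alpha$. So it is upper semicontinuous. Since $[-M,M]$ is compact, the sets
 \[
  \{V\in\cL^\alpha_0:\ \|\Pi^{\lambda V}\delta_n\|<1/M\text{ for all }|\lambda|\leq M\},\qquad n\in\Z^d,\ M=1,2,\dots,
 \]
 are open. They contain all $p^j$-periodic potentials, so their intersection is a dense $G_\delta$. For $V$ in this intersection, $\ker Q^{\lambda V}=\{0\}$ for all $\lambda$. Now (ii) follows from Theorem~\ref{thm:ball}.
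\end{proof}

\section{The singular spectrum}\label{sec:sing}

We complete the proof of Theorem~\ref{thm:main} by showing that a state with zero velocity is almost a superposition of slow Bloch waves. Note that $\Pi=\Pi^V$ commutes with $H$.

\begin{proof}[Proof of Theorem~\ref{thm:main} (ii), (iii)]
 Fix $n$, a number $s>9d/(\alpha-2)$, and $\eta\in(0,1)$. Let $j$ be large, and put
 \[
  W=V_j,\qquad P=P_j,\qquad\gamma=\eta^{-1}P^{-(\alpha-2)/3}.
 \]
 Lemma~\ref{lem:slow} provides a set $I$ consisting of $M\leq C(d,\eta)P^{3d}$ intervals. Let $\tilde I$ be its $\gamma$-neighborhood. We decompose
 \be\label{eq:decomp}
  \delta_n=(1-Z_\gamma)\delta_n+\chi_{\R\setminus I}(H^W)Z_\gamma\delta_n+\chi_I(H^W)Z_\gamma\delta_n
 \ee
 and apply $\chi_{\R\setminus\tilde I}(H)\Pi$ to each term.

 For the first term, let $B_i$ be the $p^j$-periodic operator whose fiber multiplies $\psi_\ell$ by $\partial_iE_\ell/|\nabla E_\ell|^2$ if $|\nabla E_\ell|>\gamma$, and by zero otherwise. Then $\|B_i\|\leq1/\gamma$ and $1-Z_\gamma=\sum_iQ_i^WB_i$. Since $\Pi Q_i^V=0$, the estimate \eqref{eq:QQ} gives
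 \[
  \|\Pi(1-Z_\gamma)\delta_n\|\leq\sum_i\|(Q_i^W-Q_i^V)B_i\delta_n\|\leq C\eta,
 \]
 with $C$ independent of $\eta$ and $j$. The second term of \eqref{eq:decomp} has norm at most $\eta$.

 For the third term, let $J$ be one of the $M$ intervals and let $c$ be its center. Put $Y=\chi_{\R\setminus\tilde I}(H)\chi_J(H^W)$. Then
 \[
  (H-c)Y=Y(H^W-c)+\chi_{\R\setminus\tilde I}(H)(V-W)\chi_J(H^W).
 \]
 Taking norms, we find $(\pi+1)\gamma\|Y\|\leq\pi\gamma\|Y\|+\|V-W\|_\infty$. So the third term contributes at most $M\|V-W\|_\infty/\gamma\leq CMP^{-\alpha}/\gamma$.

 As $j\to\infty$, both $MP^{-\alpha}/\gamma$ and $M\gamma^s$ tend to zero. Thus for every $\eta$ there is a set $\tilde I_\eta$, a union of $M$ intervals of length $(2\pi+2)\gamma$, such that
 \[
  M\gamma^s\leq\eta,\qquad\|\chi_{\R\setminus\tilde I_\eta}(H)\Pi\delta_n\|\leq C\eta .
 \]
 Let $\eta$ run through $2^{-1},2^{-2},\dots$. The set $\limsup\tilde I_\eta$ has zero $s$-dimensional Hausdorff measure. By the Borel--Cantelli lemma, it carries the spectral measure of $\Pi\delta_n$. We take the intersection over a sequence $s\downarrow9d/(\alpha-2)$ and then the union over $n$. This gives a set of dimension at most $9d/(\alpha-2)<1$ that carries the spectral measures of all vectors in $\ker Q$. In particular, these vectors are singular. Since $(\ker Q)^\perp\subseteq\mathcal H_{\ac}$ by Theorem~\ref{thm:ball}, the singular subspace equals $\ker Q$.
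\end{proof}

\appendix

\section{Localization at large coupling}

In both appendices, $p^j=(2^j,\dots,2^j)$ and $a=2^{-d\alpha}$. Then $\cL^\alpha$ is the space of real functions that are Lipschitz for the translation invariant metric $\rho$, with an equivalent norm. The iteration below is P\"oschel's \cite{po}. We run it in the algebra of Lipschitz functions, where the separation condition is stable.

\begin{proof}[Proof of Theorem~\ref{thm:mit} (i)]
 Being separating is clearly an open condition. For an example, let $b_j(n)\in\{0,\dots,2^d-1\}$ be the number whose binary digits are the $j$th $2$-adic digits of $n_1,\dots,n_d$. Then $V=\sum_{j\geq0}a^jb_j$ is Lipschitz, and it is separating because $(2^d-1)a/(1-a)<1$. The claim for small $\lambda$ is Theorem~\ref{thm:generic}~(i) with $W=0$.

 For large $\lambda$, let $\|\cdot\|$ be the sum of the supremum norm and the Lipschitz constant. For an operator $B=\sum_{m\in\Z^d}f_mS^m$, where $S^m$ is translation by $m$, put $\|B\|_r=\sum_m\E^{r|m|}\|f_m\|$. For $r\geq0$, this norm is submultiplicative and dominates the operator norm.

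 Let $D$ be a real function with $\|D\|\leq C$ and $|D(n)-D(n')|\geq c\rho(n,n')$. For $m\neq0$, we have $|D-D(\cdot+m)|\geq c|m|^{-d\alpha}$, so the reciprocal of this difference has norm at most $C|m|^{2d\alpha}$. For self-adjoint $B$, set
 \[
  Y=\sum_{m\neq0}\frac{f_m}{D-D(\cdot+m)}S^m .
 \]
 Then $Y^*=-Y$ and $[D,Y]=B-f_0$, and $\|Y\|_{r-\delta}\leq C\delta^{-2d\alpha}\|B\|_r$ for $0<\delta<r$. If $\|Y\|_{r-\delta}\leq1$, Taylor's formula gives
 \[
  \E^Y(D+B)\E^{-Y}=(D+f_0)+B',\qquad\|B'\|_{r-\delta}\leq C\delta^{-2d\alpha}\|B\|_r^2 .
 \]
 We start with $D=V$, $B=\lambda^{-1}\Delta$, and $r=2$, and we use $\delta=2^{-l}$ in the $l$th step. If $|\lambda|$ is large, the norms of the remainders decay super-exponentially. The diagonal part changes by $O(1/|\lambda|)$ in total, so it stays separating with uniform constants. The product of the operators $\E^Y$ converges in $\|\cdot\|_1$ to a unitary $U$ for which $U(V+\lambda^{-1}\Delta)U^*$ is diagonal. The vectors $U^*\delta_n$ form an orthonormal basis of eigenfunctions with $|U^*\delta_n(m)|\leq C\E^{-|m-n|}$.
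\end{proof}

\section{An eigenvalue at every coupling}

The example uses decimation, a standard device for hierarchical potentials \cite{kls}. Define $w:\Z\to\R$ by
\be
 w(0)=0,\qquad w(2l+1)=(-1)^l,\qquad w(2l)=a\,w(l).
\ee
Put $h_\tau=\tau(S+S^*)+w$ on $\ell^2(\Z)$.

\begin{lemma}\label{lem:zero}
 If $|\tau|<a$, then $h_\tau$ has a non-trivial kernel.
\end{lemma}

\begin{proof}
 Define signs by $s_0=1$ and $s_l=(-1)^ls_{l-1}$ for $l\in\Z$. For $\varphi\in\ell^2(\Z)$, define $u=M_\tau\varphi$ by
 \[
  u(2l)=s_l\varphi(l),\qquad u(2l+1)=-(-1)^l\tau\big(u(2l)+u(2l+2)\big).
 \]
 Then $\|M_\tau\|^2\leq1+4\tau^2$, and substitution shows that
 \[
  (h_\tau u)(2l+1)=0,\qquad(h_\tau u)(2l)=a\,s_l\,(h_{\tau^2/a}\varphi)(l).
 \]
 Let $\tau_0=\tau$ and $\tau_{j+1}=\tau_j^2/a$. Since $|\tau|<a$, we have $\sum\tau_j^2<\infty$. So the vectors $u_j=M_{\tau_0}\cdots M_{\tau_{j-1}}\delta_0$ are bounded. They satisfy $u_j(0)=1$ and $\|h_\tau u_j\|=a^j\|h_{\tau_j}\delta_0\|\to0$. Any weak limit point is a non-zero element of the kernel.
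\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mit} (ii)]
 By induction on $j$, we have $|w(l)-w(l')|\leq2a^{j-1}$ whenever $2^j$ divides $l-l'$. So $V(n)=w(n_1+\dots+n_d)$ belongs to $\cL^\alpha$. Use the coordinates $l=n_1+\dots+n_d$ and $n_2,\dots,n_d$, and take the Fourier transform in the last $d-1$ of them. Then $\Delta+\lambda V$ becomes the direct integral of the operators
 \[
  zS+\bar zS^*+\lambda w,\qquad z=1+\E^{\I k_2}+\dots+\E^{\I k_d}.
 \]
 Each is unitarily equivalent to $\lambda h_\tau$ with $\tau=|z|/\lambda$. As $d\geq2$, the function $z$ has a zero, so $|\tau|<a$ on a set of positive measure. By Lemma~\ref{lem:zero}, the direct integral has a non-trivial kernel.
\end{proof}

\end{document}
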